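# Diameter 2 versus 4 in weighted digraphs is polynomially hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known conditional lower bounds for Diameter say that a $(2-1/k-\varepsilon)$-approximation needs time $m^{1+1/(k-1)-o(1)}$. This exponent tends to 1 as the ratio tends to 2. We show that the trade-off is not tight for weighted digraphs. Under the Orthogonal Vectors hypothesis, distinguishing diameter 2 from diameter 4 needs time $m^{26/25-o(1)}$. Under the 6-Orthogonal Vectors hypothesis, the exponent can be strictly increased for every $k\ge4$. In particular, Bonnet's exponent $4/3$ for ratio $7/4-\varepsilon$ is not optimal.

## 1. Introduction

The diameter of a digraph with $n$ vertices and $m$ arcs is the maximum of $d(a,b)$ over all ordered pairs. An $\alpha$-approximation returns a value between $\mathrm{diam}/\alpha$ and $\mathrm{diam}$.

In **$r$-OV** we are given lists $A_1,\dots,A_r$, each of $N$ vectors in $\{0,1\}^D$. We must decide whether some choice of one vector per list is *orthogonal*, meaning that the chosen vectors have no common 1. The hypothesis **$r$-OVH** says that, for every $\eta>0$, no bounded-error algorithm does this in time $N^{r-\eta}\,\mathrm{poly}(D)$.

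Guessing one vector shows that $(r+1)$-OVH implies $r$-OVH. So **OVH**, the case $r=2$, is the weakest of these hypotheses. All of them follow from SETH [16]. Refutations of SETH were announced in October 2026, but they are not known to give faster algorithms for $r$-OV (see [8, §1]). We therefore state all results in terms of $r$-OVH.

### Previous results

Following [14, 3], Bonnet [5] reduced from 4-OV to show that a $(7/4-\varepsilon)$-approximation in sparse weighted digraphs needs time $n^{4/3-o(1)}$. Li [13] and Dalirrooyfard and Wein [10] generalized this, even for unweighted digraphs:

> $(\ast)$ Under $k$-OVH, a $(2-1/k-\varepsilon)$-approximation needs time $m^{1+1/(k-1)-o(1)}$.

Bonnet [6] (for $k=4$) and Dalirrooyfard, Li and Vassilevska Williams [9] extended $(\ast)$ to undirected graphs. To our knowledge, $(\ast)$ is still the best lower bound even when both weights and directions are allowed; see [1, 12].

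For weighted digraphs, ratio 2 is achievable in time $\tilde O(m)$ and ratio $3/2$ in time $\tilde O(m^{3/2})$ [7]. Abboud et al. [1] obtain intermediate ratios with exponents between $1.4$ and $1.5$.

### New results

All three theorems hold for graphs with $m=O(n)$.

**Theorem 1.** Assume OVH. For every $\eta>0$, no $O(m^{26/25-\eta})$-time algorithm distinguishes diameter at most 2 from diameter at least 4 in digraphs with weights in $\{0,1\}$. Hence every approximation ratio below 2 needs time $m^{26/25-o(1)}$.

So the optimal exponent jumps at ratio 2: it equals 1 there, and is at least $1.04$ at every smaller ratio. No bound with a fixed exponent above 1 was known for all ratios below 2.

**Theorem 2.** Assume 6-OVH. For every integer $k\ge4$ and every $\varepsilon>0$, a $(2-1/k-\varepsilon)$-approximation of the diameter of digraphs with weights in $\{0,1\}$ needs time $m^{\gamma_k-o(1)}$, where
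$$\gamma_k=1+\frac{1}{k-1-\frac1{805}}>1+\frac1{k-1}.$$
In particular, ratio $7/4-\varepsilon$ needs time $m^{4/3+1/7242-o(1)}$.

The exponents in $(\ast)$ are tight for $k=2,3$, so Theorem 2 improves every point that can be improved. The gain is numerically small. It does, however, exclude for weighted digraphs the $\tilde O(m^{4/3})$-time $5/3$-approximation that tightness of $(\ast)$ would suggest [12]. For $k=4,5$ the hypothesis is stronger than the one in $(\ast)$, though it still follows from SETH, the assumption stated in [5].

**Theorem 3.** For every $k\ge2$, the bound $(\ast)$ for unweighted digraphs already follows from OVH.

Zero weights are not essential in Theorems 1 and 2. Replacing each weight $w$ by $n^2w+1$ turns a distance $\delta$ into a value in $[n^2\delta,n^2\delta+n]$. So the inapproximability results also hold for positive, polynomially bounded integer weights.

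We do not obtain Theorems 1 and 2 for unweighted or for undirected graphs. There, Li's nondeterministic algorithms [13] are a barrier to improving $(\ast)$ by deterministic reductions from $r$-OV.

### Approach and credit

In earlier reductions, the relevant paths have boundedly many arcs and certify that boundedly many tuples are non-orthogonal. Our paths certify polynomially many tuples, one after another. The graph is too small for a vertex to record which tuples are being checked, so a path could cheat by switching tuples midway. Our main tool, the *scanner* of Section 3, ensures that a path which cheats cannot reach its intended endpoint.

The scanner combines two known convexity arguments.

- One is Behrend's [4], in the form used for dense Ruzsa–Szemerédi graphs by Alon, Moitra and Sudakov [2].
- The other underlies Hesse's shortcut lower bound [11]. Tierno and Yang [15] recently used it, with an energy coordinate like ours, to reduce Hyperclique to the different problem of Reachability Diameter.

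Section 2 abstracts the hubs and back arcs of [5, 10, 13]. Lemma 9 adapts the layered construction of [3]. All proofs below are self-contained.

### Conventions

Write $[a]=\{0,\dots,a-1\}$. The size of a graph is its number of vertices plus arcs. Every construction is deterministic and takes time within a subpolynomial factor of its stated size bound. A *no-instance* of $r$-OV is one with no orthogonal tuple.

**Lemma 4 (standard).** Fix positive integers $e_1,\dots,e_r$ with sum $e$, and $\eta>0$. If instances with list lengths $L^{e_1},\dots,L^{e_r}$ can be solved in time $L^{e-\eta}\,\mathrm{poly}(D)$, then $r$-OVH fails.

*Proof.* Take $L=\lfloor N^{1/e}\rfloor$. Cut list $j$ into pieces of length $L^{e_j}$, padding by repetition. Solving the resulting $O(N^r/L^e)$ instances takes time $N^{r-\eta/e}\,\mathrm{poly}(D)$. ∎

## 2. From verifiers to a diameter gap

Fix integers $\ell\ge1$ and $K\in\{\ell,\ell+1\}$. We use *left words* and *right words* of length at most $\ell$. Each position on each side has its own finite nonempty alphabet. Let $U_p$ be the set of left words of length $p$, and $V_q$ the set of right words of length $q$. Write $u|_j$ for the prefix of $u$ of length $j$; it is empty if $j\le0$, and is all of $u$ if $j\ge|u|$.

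A **$(p,q)$-verifier** is a digraph with an *input* vertex for each $u\in U_p$, an *output* vertex for each $v\in V_q$, and the following structure.

- **Time.** Each vertex $z$ has a time $\theta(z)\in\{0,\dots,K\}$. Inputs have time 0 and outputs have time $K$. Along an arc, time increases by 0 or 1, and this increase is the arc's weight.
- **Left memory.** Each $z$ has a left word $\lambda(z)$ of length $\max(0,p-\theta(z))$ that is a prefix of every input that reaches $z$.
- **Right memory.** Each $z$ has a right word $\rho(z)$ of length $\max(0,q-K+\theta(z))$ that is a prefix of every output reachable from $z$.

The verifier *accepts* $(u,v)$ if output $v$ is reachable from input $u$. Otherwise it *rejects* $(u,v)$.

**Lemma 5.** Suppose we have a $(p,q)$-verifier $H_{p,q}$ for all $1\le p,q\le\ell$ with $p+q>\ell$. Then we can build a digraph $G$ with weights in $\{0,1\}$, of size linear in the total size of the verifiers and word sets, such that:

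1. If every verifier accepts every pair, then $\mathrm{diam}(G)\le K$.
2. If there are $u^*\in U_\ell$ and $v^*\in V_\ell$ such that every $H_{p,q}$ rejects $(u^*|_p,v^*|_q)$, then $\mathrm{diam}(G)\ge K+\ell$.

*Proof.* Take disjoint copies of the verifiers. Add *frame vertices* $S_u$ and $T_v$ for all left words $u$ and right words $v$, including the empty word $\emptyset$. Let $u^-$ denote $u$ without its last letter. Add these arcs:

- $S_u\to S_{u^-}$ and $T_{v^-}\to T_v$, of weight 1, for nonempty $u,v$;
- the *bridge* $S_\emptyset\to T_\emptyset$, of weight $K-\ell$;
- $T_\emptyset\to S_u$ and $T_v\to S_\emptyset$, of weight 0;
- arcs of weight 0 from $S_u$ to each input $u$, and from each output $v$ to $T_v$;
- $z\to S_{\lambda(z)}$ and $T_{\rho(z)}\to z$, of weight 0, for each verifier vertex $z$.

(1) Every vertex is at distance 0 to some $S_u$ and at distance 0 from some $T_v$. So it suffices to show $d(S_u,T_v)\le K$. If $|u|+|v|\le\ell$, the route through the bridge has weight $|u|+(K-\ell)+|v|\le K$. Otherwise $H_{|u|,|v|}$ supplies a path of weight $K$.

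(2) Take any path from $S_{u^*}$ to $T_{v^*}$ and cut it into pieces at its frame vertices. We use three facts.

- **(SS)** In a piece from $S_u$ to $S_{u'}$, the word $u'$ is a prefix of $u$, and the weight is at least $|u|-|u'|$. This is clear for a frame arc. Otherwise the piece enters a verifier at input $u$ and leaves from some $z$ with $\lambda(z)=u'$, having paid $\theta(z)$. Left memory gives the claim.
- **(TT)** In a piece from $T_{v'}$ to $T_v$, the word $v'$ is a prefix of $v$, and the weight is at least $|v|-|v'|$. This follows in the same way from right memory.
- **(ST)** A piece from an $S$-vertex to a $T$-vertex is either the bridge or a *traversal* of a verifier from an input to an output. A traversal has weight $K$.

Suppose the path uses the bridge. The part before its first use either contains a traversal or consists of (SS) pieces ending at $S_\emptyset$. In both cases it weighs at least $\ell$. Symmetrically, so does the part after its last use. The total is at least $2\ell+(K-\ell)=K+\ell$.

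Suppose the path avoids the bridge. Then it contains a traversal. If there were only one, all earlier pieces would be of type (SS) and all later pieces of type (TT). The traversal would then show that some $H_{p,q}$ accepts $(u^*|_p,v^*|_q)$, a contradiction. So there are at least two traversals, and the weight is at least $2K\ge K+\ell$. ∎

To ensure $m=O(n)$, add one new vertex per arc of $G$ and join it to $S_\emptyset$ in both directions with weight 0. This does not change the diameter.

## 3. The scanner

**Lemma 6.** For a set $\mathcal K$ of size $\kappa$, there are maps $\chi$ and $\mu$ from $\mathcal K^2$ to sets of sizes $\kappa^{o(1)}$ and $\kappa^{1+o(1)}$, respectively, such that:

1. $\mu(a,\cdot)$ is injective for every $a$.
2. If $\mu(a,b')=\mu(a',b)$ and $\chi(a,b')=\chi(a',b)=\chi(a,b)$, then $a=a'$.

*Proof.* Let $s=\lceil\sqrt{\log_2\kappa}\,\rceil$ and embed $\mathcal K$ in $[2^s]^s\subseteq\mathbb Z^s$. Put $\mu(a,b)=a+b$ and $\chi(a,b)=\|a-b\|^2$. These lie in sets of sizes $2^{s^2+s}$ and $s4^s$, and (1) is clear.

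For (2), let $\delta=a'-a=b'-b$. The parallelogram law gives
$$\chi(a,b')+\chi(a',b)=\|a-b-\delta\|^2+\|a-b+\delta\|^2=2\chi(a,b)+2\|\delta\|^2.$$
Hence $\delta=0$. ∎

For the rest of this section, fix a constant integer $h\ge1$. Let $g$ and $L$ be integers with $2\le L\le g^2$; asymptotics are as $g\to\infty$. Let $X,Y$ be sets such that
$$\kappa:=Lg^{h+2}\ \text{ divides both } |X| \text{ and } |Y|,\qquad |X||Y|=(Lg)^h\kappa^2. \tag{1}$$
Call the elements of $X\times Y$ *states*. The next lemma compresses a state $L-1$ times, each time by a factor of about $g^h$, so that any substitution along the way can be detected at the ends.

**Lemma 7.** There are a colouring $\chi$ of the states with $g^{o(1)}$ colours, a set $Z$ of size $|X||Y|\,g^{-h+o(1)}$, and maps $C_1,\dots,C_{L-1}:X\times Y\to Z$ with the following property. Let $\omega_t=(x_t,y_t)$, for $t\in[L]$, be states such that

- $C_t(\omega_{t-1})=C_t(\omega_t)$ for $1\le t\le L-1$, and
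- $\omega_0$, $\omega_{L-1}$ and $(x_0,y_{L-1})$ have the same colour.

Then $\omega_0=\omega_1=\dots=\omega_{L-1}$.

*Proof.* Let $\mathcal K=[g]^h\times[Lg^2]$, a set of size $\kappa$, and take $\chi,\mu$ from Lemma 6. By (1), we may identify $X=X'\times\mathcal K$, $Y=Y'\times\mathcal K$ and $X'\times Y'=[Lg]^h$. A state is then a triple $(\xi,a,b)$, where $\xi\in[Lg]^h$, the key $a\in\mathcal K$ is part of $x$, and the key $b\in\mathcal K$ is part of $y$. Give this state the colour $\chi(a,b)$.

Write $a=(w,\varphi)$ with $w\in[g]^h$ and $\varphi\in[Lg^2]$. Define
$$C_t(\xi,a,b)=\bigl(\mu(a,b),\ \ \xi+tw,\ \ \varphi+2\langle w,\xi\rangle+t\|w\|^2\bigr).$$
The second component lies in $[2Lg]^h$ and the third in $[(3h+1)Lg^2]$. Since $Lg^2=\kappa/g^h$, we can take
$$|Z|=\kappa^{1+o(1)}(Lg)^h\kappa/g^h=|X||Y|\,g^{-h+o(1)}.$$

Now let $\omega_t=(\xi_t,a_t,b_t)$, with $a_t=(w_t,\varphi_t)$, satisfy the hypotheses. The value $\mu(a_t,b_t)$ does not depend on $t$. Apply Lemma 6(2) with $(a,b')=(a_0,b_0)$ and $(a',b)=(a_{L-1},b_{L-1})$. It gives $a_0=a_{L-1}$. Call this common key $(w^*,\varphi^*)$.

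For any state $\omega=(\xi,(w,\varphi),b)$ and $0\le t\le L$, put
$$E_t(\omega)=\varphi+2\langle w-w^*,\xi\rangle+t\|w-w^*\|^2.$$
If $C_t(\omega)=(c_1,c_2,c_3)$, then expanding gives $E_t(\omega)=c_3-2\langle w^*,c_2\rangle+t\|w^*\|^2$. Hence $E_t(\omega_{t-1})=E_t(\omega_t)$ for $1\le t\le L-1$, and the following sum telescopes:
$$\sum_{t\in[L]}\|w_t-w^*\|^2=\sum_{t\in[L]}\bigl(E_{t+1}(\omega_t)-E_t(\omega_t)\bigr)=E_L(\omega_{L-1})-E_0(\omega_0)=\varphi^*-\varphi^*=0.$$
So $w_t=w^*$ for all $t$.

Finally, $C_t$ is injective on states with a given $w$. Its second component determines $\xi$, its third then determines $\varphi$, and its first then determines $b$. Thus $\omega_{t-1}=\omega_t$ for $1\le t\le L-1$. ∎

Fix a constant $d\ge2$. Suppose we are given tables $f_{j,t}:X\times Y\to\{0,1\}^D$ for $1\le j\le d$ and $t\in[L]$. Call $(\mathbf x,\mathbf y)\in X^d\times Y^d$ **clean** if, for every $t\in[L]$, the vectors
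$$f_{1,t}(x_1,y_1),\ \dots,\ f_{d,t}(x_d,y_d)$$
have a common 1. The **type** of $(\mathbf x,\mathbf y)$ is $(\chi(x_j,y_j))_{j=1}^d$. There are $g^{o(1)}$ types.

**Lemma 8 (scanner).** For every type $\tau$ we can build a digraph with an *entry* for each $\mathbf x\in X^d$ and an *exit* for each $\mathbf y\in Y^d$, of size at most
$$D\,L\,(|X||Y|)^d\,g^{-h(d-1)+o(1)},$$
such that:

1. If $(\mathbf x,\mathbf y)$ is clean, then $\mathbf x$ reaches $\mathbf y$.
2. If $(\mathbf x,\mathbf y)$ has type $\tau$ and $\mathbf x$ reaches $\mathbf y$, then $(\mathbf x,\mathbf y)$ is clean.

*Proof.* Extend the maps of Lemma 7 by $C_0(x,y)=x$ and $C_L(x,y)=y$. Put $Z_0=X$, $Z_L=Y$, and $Z_t=Z$ for $0<t<L$. Since $|X|,|Y|\ge g^h$, every $Z_t$ has size at most $\zeta=|X||Y|g^{-h+o(1)}$.

*Main part.* There is a vertex $(t;\mathbf z)$ for $0\le t\le L$ and $\mathbf z\in Z_t^d$. Those with $t=0$ are the entries, and those with $t=L$ are the exits. For each round $t\in[L]$, coordinate $i\in[D]$ and $0\le j\le d$, there are also vertices $(t,i,j;\mathbf z)$ with $\mathbf z\in Z_{t+1}^{\,j}\times Z_t^{\,d-j}$. The arcs are:

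- $(t;\mathbf z)\to(t,i,0;\mathbf z)$ and $(t,i,d;\mathbf z)\to(t+1;\mathbf z)$;
- for each $1\le j\le d$ and each state $\omega$ of colour $\tau_j$ with $f_{j,t}(\omega)[i]=1$, all arcs $(t,i,j-1;\mathbf z)\to(t,i,j;\mathbf z')$ such that $z_j=C_t(\omega)$, $z'_j=C_{t+1}(\omega)$, and $\mathbf z,\mathbf z'$ agree elsewhere.

An arc of the second kind is specified by $t,i,j,\omega$ and the $d-1$ unchanged components. So the main part has size $O(DL(\zeta^d+|X||Y|\zeta^{d-1}))$, which is within the claimed bound.

*Bypass.* For each $j$, add fresh copies of $X$ and $Y$, with an arc $x\to y$ whenever $\chi(x,y)\ne\tau_j$. Add an arc from each entry $\mathbf x$ to the copy of $x_j$, and an arc to each exit $\mathbf y$ from the copy of $y_j$. The bypass connects exactly the pairs whose type is not $\tau$. Its size $O(|X|^d+|Y|^d+|X||Y|)$ is also within the bound.

(1) Pairs whose type is not $\tau$ use the bypass. A clean pair of type $\tau$ uses the main part: in each round, choose a coordinate $i$ with a common 1, and use the state $(x_j,y_j)$ at step $j$.

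(2) The path must lie in the main part. Let $i_t$ be its coordinate in round $t$, and let $\omega_{j,t}$ be a state that generates its arc at step $j$ of that round.

Component $j$ changes only on these arcs. Therefore $C_t(\omega_{j,t-1})=C_t(\omega_{j,t})$ for $1\le t\le L-1$. Also, the first half of $\omega_{j,0}$ is $x_j$, and the second half of $\omega_{j,L-1}$ is $y_j$. All the states $\omega_{j,t}$ have colour $\tau_j$, and so does $(x_j,y_j)$.

By Lemma 7, $\omega_{j,t}=(x_j,y_j)$ for all $t$. Hence $f_{j,t}(x_j,y_j)[i_t]=1$ for all $j$ and $t$. ∎

## 4. Proof of Theorem 1

Take $\ell=K=2$, $h=d=2$ and $L=g^2$. Then $\kappa=(Lg)^h=g^6$, so $|X|=g^{12}$ and $|Y|=g^6$ satisfy (1).

Consider an OV instance whose two lists have length $g^{26}$, and index each list by $[L]\times X\times Y\times Y$. A *candidate* is a tuple $(t_1,t_2,\mathbf x,\mathbf y,\mathbf y')$ with $t_1,t_2\in[L]$, $\mathbf x\in X^2$ and $\mathbf y,\mathbf y'\in Y^2$. It names the pair of vectors
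$$A_1(t_1,x_1,y_1,y_1'),\qquad A_2(t_2,x_2,y_2,y_2').$$
Every pair is named by a candidate. The two-letter left and right words of the candidate are
$$u=\bigl(\mathbf y',\,(\mathbf x,t_1)\bigr),\qquad v=\bigl(\mathbf y,\,(\mathbf x,t_2)\bigr).$$
Thus $|U_1|=|V_1|=g^{12}$ and $|U_2|=|V_2|=g^{38}$.

Fix two types $\tau,\tau'$. Lemma 5 needs three verifiers. In each, every vertex other than an input or output has time 1. The memory conditions at inputs and outputs are immediate.

**The verifier $H_{2,2}$.** Its middle vertices are the triples $(\mathbf y',\mathbf y,i)$ with $i\in[D]$. They have $\lambda=\mathbf y'$ and $\rho=\mathbf y$.

- Input $(\mathbf y',(\mathbf x,t_1))$ has an arc to $(\mathbf y',\mathbf y,i)$ if $A_1(t_1,x_1,y_1,y'_1)[i]=1$.
- Vertex $(\mathbf y',\mathbf y,i)$ has an arc to output $(\mathbf y,(\tilde{\mathbf x},t_2))$ if $A_2(t_2,\tilde x_2,y_2,y'_2)[i]=1$.

The size is $O(Dg^{38}g^{12})=O(Dg^{50})$. A pair of words is accepted exactly when these two vectors have a common 1.

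**The verifier $H_{2,1}$.** For each $(\mathbf y',t_1)$, take a separate scanner of type $\tau$ with tables
$$f_{1,t}(x,y)=A_1(t_1,x,y,y_1'),\qquad f_{2,t}(x,y)=A_2(t,x,y,y_2').$$
Add arcs from each input $(\mathbf y',(\mathbf x,t_1))$ to entry $\mathbf x$ of this scanner, and from each exit $\mathbf y$ to output $\mathbf y$. The vertices of this scanner have $\lambda=\mathbf y'$ and empty $\rho$, as required at time 1.

There are $g^{14}$ scanners, each of size at most $D\,g^2\,g^{36}\,g^{-2+o(1)}$. The total size is at most $Dg^{50+o(1)}$.

**The verifier $H_{1,2}$.** For each $(\mathbf y,t_2)$, take a separate scanner of type $\tau'$ with tables
$$f_{1,t}(x,y')=A_1(t,x,y_1,y'),\qquad f_{2,t}(x,y')=A_2(t_2,x,y_2,y'),$$
and reverse all its arcs. Add arcs from each input $\mathbf y'$ to its exit $\mathbf y'$, and from each entry $\mathbf x$ to output $(\mathbf y,(\mathbf x,t_2))$. Its vertices have empty $\lambda$ and $\rho=\mathbf y$. The total size is again at most $Dg^{50+o(1)}$.

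Let $G_{\tau,\tau'}$ be the graph given by Lemma 5.

*No-instances.* The verifier $H_{2,2}$ accepts every pair. Every pair is clean in every scanner, so the other two verifiers also accept every pair. Hence every $G_{\tau,\tau'}$ has diameter at most 2.

*Yes-instances.* Let $(t_1,t_2,\mathbf x,\mathbf y,\mathbf y')$ be an orthogonal candidate, with words $u^*,v^*$. Let $\tau$ and $\tau'$ be the types of $(\mathbf x,\mathbf y)$ and $(\mathbf x,\mathbf y')$.

- $H_{2,2}$ rejects $(u^*,v^*)$ by orthogonality.
- In $H_{2,1}$, input $u^*$ enters only the scanner for $(\mathbf y',t_1)$. There $(\mathbf x,\mathbf y)$ has type $\tau$ and is not clean, because of round $t=t_2$. By Lemma 8(2), $(u^*,v^*|_1)$ is rejected.
- Likewise $H_{1,2}$ rejects $(u^*|_1,v^*)$, because of round $t=t_1$ in the scanner for $(\mathbf y,t_2)$.

Hence this $G_{\tau,\tau'}$ has diameter at least 4.

Suppose an algorithm distinguishes the two cases in time $O(m^{26/25-\eta})$, where we may assume $\eta<1/25$. Run it on all $g^{o(1)}$ graphs, stopping each run at its time bound and repeating to reduce the error if it is randomized. Answer yes if some graph is reported to have diameter at least 4. This decides the instance in time $g^{52-50\eta+o(1)}\,\mathrm{poly}(D)$. By Lemma 4, OVH fails. ∎

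## 5. The trade-off

In this section $K=k$ and $\ell=k-1$. Lemma 5 then gives a gap of $k$ versus $2k-1$, and needs verifiers for all $1\le p,q\le k-1$ with $p+q\ge k$.

A candidate is now a tuple of *fields*, each ranging over a finite set. Every field belongs to exactly one list, and each list is indexed by the tuple of its fields. Each letter of a candidate's left or right word is a tuple of its fields.

We require that, for $1\le c\le k$, the left prefix of length $c-1$ and the right prefix of length $k-c$ contain no field twice between them. The set of fields in neither prefix is the *window* $W_c$. Put
$$M=\max_{1\le c\le k}|U_{c-1}|\,|V_{k-c}|.$$
Every word set has size at most $M$.

**Lemma 9.** Let $1\le p,q\le k-1$ and $p+q\ge k$. Suppose that for each list there is a $c$ with $k-q\le c\le p+1$ such that the list has no field in $W_c$. Then there is a $(p,q)$-verifier of size $O(DM)$, with all arcs of weight 1, such that:

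1. In a no-instance it accepts every pair.
2. It rejects $(u^*|_p,v^*|_q)$ whenever $u^*,v^*$ are the words of an orthogonal candidate.

*Proof.* For each $u\in U_p$, $v\in V_q$ and $i\in[D]$, form the path whose vertex at time $\theta=0,\dots,k$ is
$$\bigl(\theta,\ u|_{k-1-\theta},\ v|_{\theta-1},\ i\bigr).$$
Omit $i$ at times 0 and $k$, so that the ends are input $u$ and output $v$. Take the union of these paths, identifying equal vertices.

Along any arc, the left word can only lose final letters and the right word can only gain them. Also, $p,q\le k-1$ gives $k-1-\theta\ge p-\theta$ and $\theta-1\ge q-k+\theta$. So suitable prefixes of the stored words satisfy the memory conditions. Moreover, the only paths from $u$ to $v$ are the $D$ paths just described.

An arc leaving time $\theta$ corresponds to the data $(u|_{k-1-\theta},v|_\theta,i)$. Thus the size is $O(DM)$.

For each list choose one $c$ as in the hypothesis. Since $c-1\le p$ and $k-c\le q$, an arc leaving time $k-c$ specifies every field outside $W_c$. It therefore specifies a vector of that list. Delete the arc if this vector is 0 at the arc's coordinate $i$.

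Each pair $(u,v)$ thereby selects one vector from each list, and is accepted exactly when these vectors have a common 1. The prefixes of a candidate's words select that candidate's vectors. Both claims follow. ∎

### Proof of Theorem 2

Take $d=6$, $h=23$ and $g=L^7$. Then $\kappa=L^{176}$ and $(Lg)^h=L^{184}$, so $|X|=|Y|=L^{268}$ satisfy (1). Put
$$B=L^{805}=L|X|^3=g^{h(d-1)}.$$

The fields are $x_1,\dots,x_6\in X$, $\;y_1,\dots,y_6\in Y$, $\;t,e,e'\in[L]$, and $s_5,\dots,s_k\in[B]$. The last group is empty if $k=4$. List $A_j$ owns $x_j$ and $y_j$. In addition, $A_1$ owns $e,e',s_6,s_8,\dots$, and $A_4$ owns $t,s_5,s_7,\dots$. All six list lengths are powers of $L$.

Group the fields as
$$s_1=(e,x_1,x_2,x_3),\quad s_2=(x_4,x_5,x_6),\quad s_3=(y_4,y_5,y_6),\quad s_4=(e',y_1,y_2,y_3).$$
The words of a candidate, each of length $k-1$, are
$$u=\bigl(s_1,\ s_2,\ (t,s_3),\ s_4,\dots,s_{k-1}\bigr),\qquad v=\bigl(s_k,\dots,s_4,\ s_3,\ (t,s_2)\bigr).$$
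For $k=4$, the word $u$ ends at $(t,s_3)$.

The windows are $W_2=(s_2,t)$, $W_3=(t,s_3)$, and $W_c=s_c$ for all other $c$. Each window takes exactly $B$ values. The number of candidates and the value of $M$ are therefore
$$\Pi=B^k/L=L^{805k-1},\qquad M=\Pi/B=L^{805k-806}.$$
In particular, $\Pi=M^{\gamma_k}$.

**Verifiers for $(p,q)\ne(2,k-2)$.** Lists $A_1,A_2,A_3$ avoid the windows $W_2,W_3,W_5,W_7,\dots$. Lists $A_4,A_5,A_6$ avoid $W_1,W_4,W_6,\dots$. So every two consecutive windows, except $W_2,W_3$, include one of each kind.

The interval $\{k-q,\dots,p+1\}$ has at least two elements, and equals $\{2,3\}$ only when $(p,q)=(2,k-2)$. Hence Lemma 9 supplies every other verifier.

**The verifier for $(2,k-2)$.** Its inputs are the tuples $(e,\mathbf x)$, and its outputs are the tuples $(\mathbf y,e',s_5,\dots,s_k)$. Together they specify every field except $t$.

Fix a type $\tau$. For each value $\sigma$ of $(e,e',s_5,\dots,s_k)$, take a separate scanner of type $\tau$. Its table entry $f_{j,t}(x,y)$ is the vector of $A_j$ specified by $x_j=x$, $y_j=y$, $t$ and $\sigma$. All scanner vertices have time 2.

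Give each input a private outgoing path from time 0 to time 2. Give each output a private incoming path from time 2 to time $k$. Connect the scanner for $\sigma$ by arcs of weight 0:

- entry $\mathbf x$ receives an arc from the end of the private path of input $(e,\mathbf x)$;
- exit $\mathbf y$ sends an arc to the start of the private path of output $(\mathbf y,e',s_5,\dots,s_k)$.

For this $(p,q)$, the word $\lambda$ is empty at times at least 2, and $\rho$ is empty at times at most 2. All nonempty memory words thus occur on private paths, which determine them. So this is a verifier. By Lemma 8, its size is at most
$$O(M)+L^2B^{k-4}\cdot D\,L\,(|X||Y|)^6B^{-1}L^{o(1)}=DM^{1+o(1)}.$$

In a no-instance every pair is clean, so the verifier accepts every pair. Now suppose an orthogonal candidate has $(\mathbf x,\mathbf y)$ of type $\tau$. A path between its input and its output must pass from $\mathbf x$ to $\mathbf y$ in the scanner for its own $\sigma$. That pair is not clean, so Lemma 8(2) excludes the path.

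**Conclusion.** Lemma 5 gives $M^{o(1)}$ graphs, one per type, each of size at most $DM^{1+o(1)}$. In a no-instance all have diameter at most $k$. Otherwise at least one has diameter at least $2k-1$. A $(2-1/k-\varepsilon)$-approximation distinguishes these cases.

Suppose it ran in time $O(m^{\gamma_k-\eta})$, where we may assume $\gamma_k-\eta>1$. We would then decide the instance in time $\Pi\,M^{-\eta+o(1)}\,\mathrm{poly}(D)$. By Lemma 4, 6-OVH would fail. ∎

### Proof of Theorem 3

Take fields $s_1,\dots,s_k\in[L]$. List $A_1$ owns the odd-numbered fields and $A_2$ owns the even-numbered ones. The words are $(s_1,\dots,s_{k-1})$ and $(s_k,\dots,s_2)$. Then $W_c=s_c$ and $M=L^{k-1}$.

Each list avoids one of any two consecutive windows, so Lemma 9 supplies all the verifiers. Lemma 5, without the padding, gives a graph $G$ of size $O(DL^{k-1})$ with a gap of $k$ versus $2k-1$.

To remove the weights, extend $\lambda,\rho$ to the frame by $\lambda(S_u)=u$, $\rho(T_v)=v$ and $\rho(S_u)=\lambda(T_v)=\emptyset$. Fix a constant integer $R\ge2$. Replace each arc $a\to b$ of weight 1 by a path of $R$ arcs. For each interior vertex $z$ of this path, add arcs $z\to S_{\lambda(a)}$ and $T_{\rho(b)}\to z$. Now give every arc length 1. The resulting graph $G'$ has size $O(DL^{k-1})$ and satisfies $m=O(n)$.

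In a no-instance, $d(S_u,T_v)\le kR+2$ for all $u,v$. Every vertex is within one arc to an $S$-vertex and within one arc from a $T$-vertex. So $\mathrm{diam}(G')\le kR+4$.

In a yes-instance, cut a path from $S_{u^*}$ to $T_{v^*}$ into pieces as in Lemma 5.

- An (ST) piece uses none of the added arcs.
- An (SS) piece can use an added arc only as its last arc $z\to S_{\lambda(a)}$. It has then passed through $a$. In $G$, the vertex $a$ either equals $S_{\lambda(a)}$ or has an arc of weight 0 to it.
- The symmetric statement holds for the first arc of a (TT) piece.

So each piece of these three kinds either is closed or is at least $R$ times as long as a piece of $G$ with the same ends. The proof of Lemma 5(2) used nothing about the remaining pieces. It therefore gives $\mathrm{diam}(G')\ge(2k-1)R$.

Choose $R$ with $(2k-1)R/(kR+4)>2-1/k-\varepsilon$. For small $\eta>0$, an approximation running in time $O(m^{k/(k-1)-\eta})$ would decide the instance in time $L^{k-(k-1)\eta+o(1)}\,\mathrm{poly}(D)$. By Lemma 4, OVH would fail. ∎
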